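\documentclass[11pt,fleqn]{article}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{A sharp condition for $C^1$ regularity of degenerate convex systems in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a convex function on $\R^{m\times 2}$ such that $DF$ is Lipschitz and $(DF)^{-1}$ has modulus of continuity $\omega$. We prove that all minimizers of $\int F(Du)\,dx$ are $C^1$ provided
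\begin{align*}
\int_0^1\frac{\omega(t)}{t}\,dt<\infty.
\end{align*}
For $m\geq 4$ and every $\omega$ violating this condition, we construct such an $F$ with a Lipschitz minimizer which is not differentiable. Hence the $C^1$ theorem of De Silva and Savin for scalar problems does not extend to systems. It does extend to all real-analytic strictly convex integrands, whatever their degeneracy set. We also show that, already in $\R^{2\times 2}$, H\"older continuity of both $DF$ and its inverse does not imply $C^1$ regularity.
\end{abstract}

\section{Introduction}

Around 1940, Morrey proved that minimizers $u\colon B_1\subset\R^2\to\R^m$ of
\begin{align}\label{eq:energy}
\int_{B_1}F(Du)\,dx
\end{align}
have H\"older continuous gradient if $F$ is uniformly elliptic, that is, $0<\lambda\leq D^2F\leq\Lambda$ (see \cite{Morrey}). The number $m$ of components plays no role in his theorem. This is specific to the plane: in higher dimensions, vector-valued minimizers can be singular \cite{SY,MS}.

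When ellipticity is dropped, the basic question is whether strict convexity of $F$ forces Lipschitz minimizers to be $C^1$. It has been studied mostly for $m=1$, see the survey \cite{MooneySurvey}. In the plane, De Silva and Savin \cite{DSS} gave a positive answer if ellipticity is never lost from below and from above at the same point. In particular, either one of Morrey's two bounds suffices for a strictly convex scalar problem. Their result was extended by Lacombe and Lamy \cite{LL} and by Lamy and Tione \cite{LT}. In dimension four, Mooney \cite{Mooney20} found a strictly convex counterexample.

The scalar arguments depend on a maximum principle for the gradient, which systems do not have. For $m\geq2$, degenerate integrands have been treated under structural assumptions, such as the radial structure in Uhlenbeck's theorem \cite{U}. The closest planar result we know is due to De Filippis, Koch and Kristensen \cite{DKK}. It covers a large class of integrands with $(p,q)$-growth, whose Hessian may degenerate at the origin only. To our knowledge, it was open whether strict convexity, alone or together with one of Morrey's bounds, implies $C^1$ regularity for planar systems.

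We show that it does not, and we identify the exact condition under which one bound is enough. We call \emph{modulus} a continuous concave function $\omega\colon[0,\infty)\to[0,\infty)$ with $\omega(0)=0$ and $\omega(t)\geq t$ for all $t$. (The last requirement can always be met by adding $t$.) We consider convex functions $F\in C^1(\R^{m\times2})$ such that, for some $L\geq1$,
\begin{align}\label{eq:class}
L^{-1}|DF(X)-DF(X')|\leq|X-X'|\leq L\,\omega\big(|DF(X)-DF(X')|\big)
\end{align}
for all $X,X'\in\R^{m\times2}$. Such functions are strictly convex, and $\omega(t)=t$ corresponds to uniform ellipticity. By a minimizer we mean a map which minimizes \eqref{eq:energy} under smooth compactly supported perturbations, or equivalently a weak solution of $\dv DF(Du)=0$.

\begin{theorem}\label{t:main}
Let $\omega$ be a modulus.
\begin{enumerate}
\item[(i)] Assume that
\begin{align}\label{eq:dini}
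\int_0^1\frac{\omega(t)}{t}\,dt<\infty.
\end{align}
Then, for every $m\geq1$ and every convex $F$ satisfying \eqref{eq:class}, all minimizers $u\in H^1(B_1;\R^m)$ belong to $C^1(B_1;\R^m)$.
\item[(ii)] Assume that \eqref{eq:dini} fails, and let $m\geq4$. Then there is a convex $F$ satisfying \eqref{eq:class} with a Lipschitz minimizer which is not differentiable at the origin. There is also such an $F$ with an $H^1$ minimizer which is not Lipschitz near the origin.
\end{enumerate}
\end{theorem}

\begin{remark}\label{r:dual}
The same condition \eqref{eq:dini} governs $C^1$ and Lipschitz regularity for uniformly convex integrands whose gradient has modulus $\omega$, that is, under the assumption
\begin{align}\label{eq:dual}
L^{-1}|X-X'|\leq|DF(X)-DF(X')|\leq L\,\omega(|X-X'|).
\end{align}
Indeed, under either assumption $DF$ is continuous, injective and proper, hence a homeomorphism of $\R^{m\times2}$, and its inverse is the gradient of the Legendre transform $F^*$. Let $J$ be the rotation of angle $\pi/2$. Replacing $F$ by $\widetilde F(Z)=F^*(ZJ)$ exchanges \eqref{eq:class} and \eqref{eq:dual}. If $u$ is a minimizer for $F$, then $DF(Du)=Dv\,J$ for some $v\in H^1$, and $D\widetilde F(Dv)=-Du\,J$ is divergence-free. So $v$ is a minimizer for $\widetilde F$, and it is $C^1$, or Lipschitz, exactly when $u$ is.
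\end{remark}

For Lipschitz minimizers, the proof of (i) only uses \eqref{eq:class} on a bounded set. This gives a complete answer in the analytic category, which is the setting of Hilbert's nineteenth problem.

\begin{corollary}\label{c:analytic}
Let $m\geq1$ and let $F\colon\R^{m\times2}\to\R$ be real-analytic and strictly convex. Then every Lipschitz minimizer of \eqref{eq:energy} is $C^1$.
\end{corollary}

The set where $D^2F$ degenerates is not restricted in any way. For instance, one may take $F(X)=\sum_j(A_j:X)^4$ for any finite family $(A_j)$ spanning $\R^{m\times2}$.

Theorem~\ref{t:main}(i) is sharp in three respects.
\begin{itemize}
\item By (ii), the Dini condition \eqref{eq:dini} cannot be weakened at all when $m\geq4$. For scalar Lipschitz minimizers, in contrast, it is superfluous by \cite{DSS}.
\item The conclusion cannot be strengthened to H\"older continuity of $Du$, even if $\omega$ is a H\"older modulus (Remark~\ref{r:holder}).
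\item The Lipschitz bound on $DF$ cannot be replaced by a second Dini condition. In Section~\ref{s:2x2} we give a strictly convex $F$ on $\R^{2\times2}$, with $DF$ and $(DF)^{-1}$ both locally $\frac13$-H\"older, for which $z^2/|z|$ is a minimizer. Thus strict convexity alone fails to give $C^1$ regularity in the plane for every $m\geq2$.
\end{itemize}
We do not know whether (ii) holds for $m\in\{2,3\}$, nor whether Corollary~\ref{c:analytic} holds for all strictly convex $F\in C^\infty$.

Two recent counterexamples are related to (ii). Guerra and Tione \cite{GT} constructed a singular planar minimizer for a smooth strongly polyconvex integrand, which is not convex. Strong \cite{Strong} constructed non-Lipschitz vector-valued minimizers in dimensions $n\geq3$ for the squared distance to a convex set, which is not strictly convex. He also indicates, for that integrand, the possibility of planar examples behaving like $x\log\log(1/|x|)$. Our unbounded gradients come from a slow drift of the same kind.

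The proof of (i) starts from Widman's hole-filling argument \cite{W}, applied to the stress $Y=DF(Du)$. If $d_k$ is the $L^2$ norm of $\nabla Y$ on the $k$-th dyadic annulus around a point, we obtain
\begin{align*}
\sum_{j\geq k}d_j^2\leq C\,d_k\,\omega(d_k).
\end{align*}
Nonlinear hole-filling inequalities of a related type were used by Frehse and Seregin \cite{FrS}. This one gives no geometric decay in general. However, the summation device which \L ojasiewicz \cite{Loj} used to bound the length of gradient trajectories shows that it implies $\sum d_k<\infty$ under \eqref{eq:dini}, and this is enough for continuity.

For (ii) we prescribe the map first and build the integrand afterwards, as in \cite{SY,MS}. The main step is to find a map $u$ and a divergence-free stress $Y$ whose values are compatible with a convex function of class $C^{1,1}$.

\begin{proposition}\label{p:data}
Let $\rho$ be a modulus of class $C^2$ on $(0,\infty)$ such that
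\begin{align}\label{eq:rho}
t|\rho''(t)|\leq2\rho'(t)\quad\forall t>0,\qquad\text{and}\qquad\int_0^1\frac{\rho(t)}{t}\,dt=\infty.
\end{align}
There exist $u\in H^1(B_1;\R^4)$, a divergence-free $Y\in L^2(B_1;\R^{4\times2})$, a function $f\colon B_1\setminus\{0\}\to\R$ and $\Lambda\geq1$, such that $X=Du$ and $Y$ are continuous in $B_1\setminus\{0\}$ and the quantity
\begin{align}\label{eq:D}
\cD(x,y)=f(x)-f(y)-Y(y):(X(x)-X(y))
\end{align}
satisfies, for all $x,y\in B_1\setminus\{0\}$,
\begin{align}\label{eq:data}
|Y(x)-Y(y)|^2\leq\Lambda\,\cD(x,y),\qquad|X(x)-X(y)|\leq\Lambda\,\rho\big(\sqrt{\cD(x,y)}\big).
\end{align}
The map $u$ can be chosen Lipschitz and not differentiable at $0$. It can also be chosen not Lipschitz near $0$.
\end{proposition}

The map $u$ has two complex components, and on each of them $Y$ is the cofactor matrix of a gradient. The Euler--Lagrange equation then reduces to the identity $\dv\cof Dv=0$; this way of producing an elliptic equation, by embedding given matrices in the graph of a monotone field, is used for elliptic curves in \cite{LLP22}. As in \cite{Z,FaS,LLP22}, the relevant inequalities are read off from the conformal and anticonformal parts. The first component is a slowly decaying multiple of $z^2/|z|$. It is $C^1$, and contributes a positive term to $\cD$. The second component is almost conformal, with a conformal part that has no limit at the origin. Its small anticonformal part contributes a negative term to $\cD$, which the first component absorbs.

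Section~\ref{s:basic} contains two general lemmas, a continuity criterion and an extension result. Proposition~\ref{p:data} is proved in Section~\ref{s:data}. Theorem~\ref{t:main} and Corollary~\ref{c:analytic} are deduced in Section~\ref{s:proof}, and Section~\ref{s:2x2} presents the example in $\R^{2\times2}$.

\section{Basic ingredients: continuity criterion and convex extension}\label{s:basic}

We write $X:Y$ for the Euclidean scalar product of matrices, and take divergences row by row. Every modulus $\omega$ is a subadditive increasing bijection of $[0,\infty)$, and $\omega(t)/t$ is nonincreasing. In particular
\begin{align}\label{eq:modulus}
\omega(\lambda t)\leq\max(1,\lambda)\,\omega(t)\qquad\forall\lambda,t\geq0.
\end{align}

\begin{lemma}\label{l:cont}
Let $\omega$ be a modulus satisfying \eqref{eq:dini}. Let $K\subset\R^{m\times2}\times\R^{m\times2}$ be such that
\begin{align}\label{eq:K}
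|Y-Y'|^2\leq L\,(X-X'):(Y-Y'),\qquad|X-X'|\leq L\,\omega(|Y-Y'|),
\end{align}
for all $(X,Y),(X',Y')\in K$. If $u\in H^1(B_1;\R^m)$ and $Y\in L^2(B_1;\R^{m\times2})$ satisfy $\dv Y=0$ and $(Du,Y)\in K$ a.e., then $Du$ and $Y$ are continuous in $B_1$.
\end{lemma}

\begin{lemma}\label{l:ext}
Let $\rho,\omega$ be moduli such that
\begin{align}\label{eq:rhoomega}
\rho(t)\leq64\,\omega\big(t^2/\rho(t)\big)\qquad\forall t>0.
\end{align}
Let $S$ be a nonempty set, and let $X,Y\colon S\to\R^{m\times2}$ and $f\colon S\to\R$ satisfy \eqref{eq:data} for some $\Lambda\geq1$ and all $x,y\in S$, with $\cD$ given by \eqref{eq:D}. Then there is a convex $F\in C^1(\R^{m\times2})$ satisfying \eqref{eq:class} such that $DF(X(x))=Y(x)$ for all $x\in S$.
\end{lemma}

\begin{remark}\label{r:moreau}
Lemma~\ref{l:ext} is a variant of the convex extension theorems of \cite{AM,ALM}. We give a direct proof based on the following classical fact \cite{Moreau}, \cite[\S31]{R}. If $H\colon\R^N\to(-\infty,\infty]$ is convex, lower semicontinuous and not identically $+\infty$, then its Moreau envelope
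\begin{align*}
H_\Lambda(X)=\min_P\Big\{H(P)+\frac\Lambda2|X-P|^2\Big\}
\end{align*}
is convex, has a $\Lambda$-Lipschitz gradient, and
\begin{align}\label{eq:moreau}
DH_\Lambda(X)=Y\quad\Longleftrightarrow\quad Y\in\partial H(X-Y/\Lambda).
\end{align}
Taking $\Lambda=1$, we see that the resolvent $(I+\partial H)^{-1}$ is defined on all of $\R^N$ and is the gradient of a convex $C^1$ function.
\end{remark}

\begin{proof}[Proof of Lemma~\ref{l:cont}]
Set $X=Du$. Constants $C$ depend only on $L$.

\medskip
\noindent\textit{Step 1: an energy inequality.}
For $k=1,2$ and small $h>0$ let $\delta_kw=(w(\cdot+he_k)-w)/h$. Fix $A\in\R^{m\times2}$ and $0\leq\zeta\in C_c^\infty(B_1)$. We use the first inequality in \eqref{eq:K}, and test $\dv\delta_kY=0$ with $\zeta(\delta_ku-Ae_k)$, to get
\begin{align}\label{eq:diffq}
\frac1L\int\zeta|\delta_kY|^2\leq\int\zeta\,\delta_kX:\delta_kY=-\int(\delta_ku-Ae_k)\cdot(\delta_kY\,\nabla\zeta).
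\end{align}
With $A=0$ and $\zeta=\eta^2$ this yields $\int\eta^2|\delta_kY|^2\leq4L^2\int|\nabla\eta|^2|\delta_ku|^2$. Hence $Y\in H^1_{\rm loc}(B_1)$. We may therefore let $h\to0$ in \eqref{eq:diffq}, and summing over $k$ we obtain
\begin{align}\label{eq:cacc}
\int\zeta|\nabla Y|^2\leq L\int|X-A|\,|\nabla Y|\,|\nabla\zeta|.
\end{align}

\medskip
\noindent\textit{Step 2: hole filling.}
Fix a ball $B_R(x_0)\subset\subset B_1$. For $k\geq0$ set $r_k=2^{-k}R$ and
\begin{align*}
\cA_k=B_{r_k}(x_0)\setminus B_{r_{k+1}}(x_0),\qquad d_k=\|\nabla Y\|_{L^2(\cA_k)},\qquad E_k=\sum_{j\geq k}d_j^2.
\end{align*}
In \eqref{eq:cacc} let $A$ be the average of $X$ on $\cA_k$, and let $\zeta$ be supported in $B_{r_k}(x_0)$, equal to $1$ on $B_{r_{k+1}}(x_0)$, with $|\nabla\zeta|\leq4/r_k$. This gives
\begin{align*}
E_{k+1}\leq C\,d_k\Big(\fint_{\cA_k}\fint_{\cA_k}|X(x)-X(y)|^2\,dx\,dy\Big)^{1/2}.
\end{align*}
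If $d_k>0$, then \eqref{eq:K} and \eqref{eq:modulus} imply
\begin{align*}
|X(x)-X(y)|\leq L\,\omega(d_k)\Big(1+\frac{|Y(x)-Y(y)|}{d_k}\Big)\qquad\text{for a.e. }x,y.
\end{align*}
Since we are in dimension two, Poincar\'e's inequality bounds the average of $|Y(x)-Y(y)|^2$ over $\cA_k\times\cA_k$ by $Cd_k^2$. Thus $E_{k+1}\leq Cd_k\omega(d_k)$, and this also holds if $d_k=0$. Adding $d_k^2\leq d_k\omega(d_k)$, we find $C_0=C_0(L)$ such that
\begin{align}\label{eq:hole}
E_k\leq C_0\,d_k\,\omega(d_k)\qquad\forall k\geq0.
\end{align}

\medskip
\noindent\textit{Step 3: summation.}
Define $t_k\geq0$ by $C_0t_k\omega(t_k)=E_k$. The sequence $(t_k)$ is nonincreasing, and $t_k\leq d_k$ by \eqref{eq:hole}. In particular
\begin{align}\label{eq:tk}
(k+1)t_k^2\leq d_0^2+\dots+d_k^2\leq E_0.
\end{align}
If $t_k=0$ then $d_k=0$. If $t_k>0$, then
\begin{align*}
d_k\leq\frac{d_k^2}{t_k}=\frac{E_k-E_{k+1}}{t_k}
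&=C_0\Big((t_k-t_{k+1})\frac{\omega(t_k)}{t_k}+\frac{t_{k+1}}{t_k}\big(\omega(t_k)-\omega(t_{k+1})\big)\Big)\\
&\leq C_0\Big(\int_{t_{k+1}}^{t_k}\frac{\omega(t)}{t}\,dt+\omega(t_k)-\omega(t_{k+1})\Big),
\end{align*}
because $\omega(t)/t$ is nonincreasing. For the same reason $\omega(t_k)\leq\int_0^{t_k}\omega(t)\,dt/t$. Summing and using \eqref{eq:tk}, we arrive at
\begin{align}\label{eq:sum}
\sum_{j\geq k}d_j\leq2C_0\int_0^{\sqrt{E_0/(k+1)}}\frac{\omega(t)}{t}\,dt.
\end{align}

\medskip
\noindent\textit{Step 4: conclusion.}
Let $x_0$ vary in a compact subset of $B_1$, with $R$ fixed and small, so that $E_0$ is bounded independently of $x_0$. The average $Y_k(x_0)$ of $Y$ over $\cA_k$ is a continuous function of $x_0$. By Poincar\'e's inequality on $\cA_k\cup\cA_{k+1}$,
\begin{align*}
|Y_{k+1}(x_0)-Y_k(x_0)|\leq C(d_k+d_{k+1}).
\end{align*}
By \eqref{eq:sum} and \eqref{eq:dini}, the sequence $(Y_k)$ converges uniformly. Its limit agrees with $Y$ at Lebesgue points, so $Y$ has a continuous representative. By the second inequality in \eqref{eq:K}, so does $X$.
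\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:ext}]
We construct $F$ as a Moreau envelope. In view of \eqref{eq:moreau} we set
\begin{align*}
P(x)=X(x)-\frac{Y(x)}{\Lambda},\qquad h(x)=f(x)-\frac{|Y(x)|^2}{2\Lambda}.
\end{align*}
From \eqref{eq:data} and $\rho(t)\geq t$ we get
\begin{align}
&h(x)-h(y)-Y(y):(P(x)-P(y))=\cD(x,y)-\frac{|Y(x)-Y(y)|^2}{2\Lambda}\geq\frac12\cD(x,y),\label{eq:h}\\
&|P(x)-P(y)|\leq2\Lambda\,\rho\big(\sqrt{\cD(x,y)}\big).\label{eq:P}
\end{align}
Let $\chi(r)=\rho^{-1}(r/(2\Lambda))$ and
\begin{align*}
\Phi(Q)=\int_0^{|Q|}\frac{\chi(r)^2}{r}\,dr\qquad\text{for }Q\in\R^{m\times2}.
\end{align*}
Since $\chi(r)/r$ is nondecreasing, $\Phi(Q)$ is a convex nondecreasing function of $|Q|^2$, and
\begin{align}\label{eq:Phi}
\tfrac12\chi(|Q|/2)^2\leq\Phi(Q)\leq\tfrac12\chi(|Q|)^2.
\end{align}
A convex function on $[0,\infty)$ which vanishes at $0$ is superadditive. So the parallelogram identity gives
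\begin{align}\label{eq:parallel}
\frac{\Phi(Q)+\Phi(Q')}{2}\geq\Phi\Big(\frac{Q+Q'}{2}\Big)+\Phi\Big(\frac{Q-Q'}{2}\Big).
\end{align}

Consider the convex lower semicontinuous function
\begin{align*}
H(Q)=\sup_{y\in S}\big\{h(y)+Y(y):(Q-P(y))+\Phi(Q-P(y))\big\}.
\end{align*}
By \eqref{eq:P} and \eqref{eq:Phi} we have $\Phi(P(x)-P(y))\leq\cD(x,y)/2$. Hence \eqref{eq:h} shows that $H(P(x))=h(x)$, and then $Y(x)\in\partial H(P(x))$ because $\Phi\geq0$. Moreover \eqref{eq:parallel} implies
\begin{align*}
\frac{H(Q)+H(Q')}{2}\geq H\Big(\frac{Q+Q'}{2}\Big)+\Phi\Big(\frac{Q-Q'}{2}\Big).
\end{align*}
Let $Z\in\partial H(Q)$ and $Z'\in\partial H(Q')$. We bound $H((Q+Q')/2)$ from below by the average of the two corresponding supporting affine functions, and obtain
\begin{align}\label{eq:mono}
(Z-Z'):(Q-Q')\geq4\,\Phi\Big(\frac{Q-Q'}{2}\Big).
\end{align}
Assume $Q\neq Q'$ and set $t=\chi(|Q-Q'|/4)$, so that $|Q-Q'|=8\Lambda\rho(t)$. Then \eqref{eq:mono} and \eqref{eq:Phi} give $t^2/\rho(t)\leq4\Lambda|Z-Z'|$. Using \eqref{eq:rhoomega} and \eqref{eq:modulus} we deduce
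\begin{align}\label{eq:invmod}
|Q-Q'|\leq2^{11}\Lambda^2\,\omega(|Z-Z'|).
\end{align}

Now let $F=H_\Lambda$. It is convex with Lipschitz gradient, and $DF(X(x))=Y(x)$ by \eqref{eq:moreau}. Given matrices $M,M'$, we apply \eqref{eq:invmod} with $Z=DF(M)$, $Q=M-Z/\Lambda$, and likewise for $M'$. This gives
\begin{align*}
|M-M'|\leq|Q-Q'|+|Z-Z'|\leq(2^{11}\Lambda^2+1)\,\omega(|Z-Z'|),
\end{align*}
so $F$ satisfies \eqref{eq:class}.
\end{proof}

\section{Proof of Proposition~\ref{p:data}}\label{s:data}

We identify $\R^2$ with $\C$ and denote by $[z_+,z_-]\in\R^{2\times2}$ the matrix of the map $\xi\mapsto z_+\xi+z_-\bar\xi$. Then
\begin{align*}
&[z_+,z_-]:[w_+,w_-]=2\re(z_+\bar w_++z_-\bar w_-),\\
&\det[z_+,z_-]=|z_+|^2-|z_-|^2,\qquad\cof[z_+,z_-]=[z_+,-z_-].
\end{align*}
Points of $B_1\setminus\{0\}$ are written $x=e^{-s+i\theta}$ with $s>0$. For an integer $k$ and a $C^1$ function $\gamma$, the map $w(x)=|x|\gamma(s)e^{ik\theta}$ has gradient
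\begin{align}\label{eq:grad}
Dw=\frac12\Big[\big((1+k)\gamma-\gamma'\big)e^{i(k-1)\theta},\ \big((1-k)\gamma-\gamma'\big)e^{i(k+1)\theta}\Big].
\end{align}

We define two amplitudes $a,b$ on $[0,\infty)$ by
\begin{align}\label{eq:ode}
b'=-\frac{b^2}{4\rho(b)},\qquad b(0)=1,\qquad a=\rho(b).
\end{align}
Since $\rho(t)\geq t$, we have $-b/4\leq b'<0$. So $a$ and $b$ are positive $C^2$ functions on $[0,\infty)$, and they decrease to $0$. Changing variables we find
\begin{align}\label{eq:tau}
\tau(s):=\int_0^sb(\xi)\,d\xi=4\int_{b(s)}^1\frac{\rho(t)}{t}\,dt\longrightarrow\infty\qquad\text{as }s\to\infty.
\end{align}
This is the only place where the divergence of the integral in \eqref{eq:rho} is used.

\begin{lemma}\label{l:ab}
The function $|b'|$ is nonincreasing, $|b'|\leq|a'|$, and for $\gamma\in\{a,b\}$ we have
\begin{align*}
|\gamma'|\leq\tfrac14\gamma,\qquad|\gamma''|\leq\tfrac12|\gamma'|.
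\end{align*}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:ab}]
As $\rho$ is concave and $\rho(t)\geq t$ for all $t$, we have $1\leq\rho'(t)\leq\rho(t)/t$. Since $a'=\rho'(b)b'$, this gives $|b'|\leq|a'|\leq b/4\leq a/4$. It also shows that the derivative of $t^2/\rho(t)$ lies in $(0,2]$, so that $0\leq b''\leq|b'|/2$. Finally
\begin{align*}
a''=\rho''(b)(b')^2+\rho'(b)b''.
\end{align*}
The first term lies in $[-|a'|/2,0]$, by \eqref{eq:rho} and $|b'|\leq b/4$. The second lies in $[0,|a'|/2]$.
\end{proof}

Given $x=e^{-s+i\theta}$ and $y=e^{-\sigma+i\vartheta}$, we write $\Delta w=w(x)-w(y)$ for any function $w$, and set
\begin{align*}
\bar s=\max(s,\sigma),\qquad\ell=|e^{i\theta}-e^{i\vartheta}|,\qquad\delta=|b(s)-b(\sigma)|+b(\bar s)\,\ell.
\end{align*}
We will use the elementary inequality
\begin{align}\label{eq:elem}
|\gamma(s)e^{ik\theta}-\gamma(\sigma)e^{ik\vartheta}|\leq|\gamma(s)-\gamma(\sigma)|+k\,|\gamma(\bar s)|\,\ell\qquad\text{for }k\geq1.
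\end{align}

The first component of our map, and the potential of its stress, are
\begin{align*}
u_1(x)=a(s)\frac{x^2}{|x|},\qquad v_1(x)=b(s)\frac{x^2}{|x|}.
\end{align*}
For $\gamma\in\{a,b\}$ let $\gamma_+=3\gamma-\gamma'$ and $\gamma_-=\gamma+\gamma'$. By \eqref{eq:grad},
\begin{align*}
X_1:=Du_1=\frac12\big[a_+e^{i\theta},-a_-e^{3i\theta}\big],\qquad
Y_1:=\cof Dv_1=\frac12\big[b_+e^{i\theta},b_-e^{3i\theta}\big].
\end{align*}
We set
\begin{align*}
f_1(x)=\frac12\int_0^s(a_+'b_+-a_-'b_-)\,d\xi,
\end{align*}
and define $\cD_1$ by \eqref{eq:D} with $(X_1,Y_1,f_1)$ in place of $(X,Y,f)$.

\begin{lemma}\label{l:first}
For an absolute constant $C$ and all $x,y\in B_1\setminus\{0\}$ we have
\begin{align*}
\cD_1(x,y)\geq\tfrac38\delta^2,\qquad|\Delta Y_1|\leq C\delta,\qquad|\Delta X_1|\leq C\rho(\delta).
\end{align*}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:first}]
Let $\phi=\theta-\vartheta$. We have
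\begin{align*}
X_1(x):Y_1(y)=\frac12\big(a_+(s)b_+(\sigma)\cos\phi-a_-(s)b_-(\sigma)\cos3\phi\big),
\end{align*}
and therefore $\cD_1(x,y)=\mathrm I+\mathrm{II}$, where
\begin{align*}
\mathrm I&=\frac12\int_\sigma^s\int_\sigma^\xi\big(a_+'(\xi)b_+'(\eta)-a_-'(\xi)b_-'(\eta)\big)\,d\eta\,d\xi,\\
\mathrm{II}&=\frac12\big(a_+(s)b_+(\sigma)(1-\cos\phi)-a_-(s)b_-(\sigma)(1-\cos3\phi)\big).
\end{align*}
By Lemma~\ref{l:ab} we have $\gamma_+'\leq-\frac52|\gamma'|$ and $|\gamma_-'|\leq\frac32|\gamma'|$ for $\gamma\in\{a,b\}$. So the integrand in $\mathrm I$ is at least
\begin{align*}
4|a'(\xi)|\,|b'(\eta)|\geq4\,b'(\xi)\,b'(\eta).
\end{align*}
Whichever of $s,\sigma$ is larger, the iterated integral of a nonnegative function is nonnegative. Hence
\begin{align*}
\mathrm I\geq(b(s)-b(\sigma))^2.
\end{align*}
To bound $\mathrm{II}$ we use $1-\cos3\phi\leq9(1-\cos\phi)=\frac92\ell^2$, together with
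\begin{align*}
a_+\geq3a,\qquad b_+=3b+|b'|,\qquad0\leq a_-\leq a,\qquad0\leq b_-=b-|b'|.
\end{align*}
The terms proportional to $a(s)b(\sigma)$ cancel, and we are left with
\begin{align*}
\mathrm{II}\geq3\,a(s)\,|b'(\sigma)|\,\ell^2\geq3\,a(\bar s)\,|b'(\bar s)|\,\ell^2=\tfrac34\,b(\bar s)^2\ell^2.
\end{align*}
Here we used that $a$ and $|b'|$ are nonincreasing, and then \eqref{eq:ode}. Adding the two bounds gives $\cD_1\geq\frac38\delta^2$.

Next, $|\gamma_\pm|\leq4\gamma$ and $|\gamma_\pm'|\leq4|\gamma'|$ for $\gamma\in\{a,b\}$. Since $a$ and $b$ are monotone, \eqref{eq:elem} gives $|\Delta Y_1|\leq C\delta$ and
\begin{align*}
|\Delta X_1|\leq C\big(|a(s)-a(\sigma)|+a(\bar s)\ell\big).
\end{align*}
By subadditivity, $|a(s)-a(\sigma)|\leq\rho(|b(s)-b(\sigma)|)\leq\rho(\delta)$. By concavity and $\ell\leq2$, we also have $a(\bar s)\ell\leq2\rho(b(\bar s)\ell/2)\leq2\rho(\delta)$.
\end{proof}

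The second component is
\begin{align*}
u_2(x)=g(s)\,x,\qquad\text{with either}\quad g=e^{i\tau}\quad\text{or}\quad g=\tau,
\end{align*}
where $\tau$ is defined in \eqref{eq:tau}. By \eqref{eq:grad},
\begin{align*}
X_2:=Du_2=[p,q],\qquad p=g-\tfrac12g',\qquad q=-\tfrac12g'e^{2i\theta}.
\end{align*}
We set $Y_2=\cof X_2$ and $f_2=\det X_2$, and define $\cD_2$ accordingly.

\begin{lemma}\label{l:second}
For both choices of $g$ and all $x,y\in B_1\setminus\{0\}$ we have
\begin{align*}
\cD_2(x,y)\geq\tfrac12|\Delta p|^2-4\delta^2,\qquad|\Delta X_2|^2=|\Delta Y_2|^2\leq3|\Delta p|^2+8\delta^2.
\end{align*}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:second}]
The determinant is a quadratic form with gradient $\cof$, so
\begin{align*}
\cD_2(x,y)=\det(\Delta X_2)=|\Delta p|^2-|\Delta q|^2.
\end{align*}
Also $|\Delta X_2|^2=|\Delta Y_2|^2=2|\Delta p|^2+2|\Delta q|^2$. It is therefore enough to show that
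\begin{align}\label{eq:q}
|\Delta q|^2\leq\tfrac12|\Delta p|^2+4\delta^2.
\end{align}
By \eqref{eq:elem}, the function $q_0=-\frac12be^{2i\theta}$ satisfies $|\Delta q_0|\leq\delta$. If $g=\tau$, then $q=q_0$ and \eqref{eq:q} follows.

If $g=e^{i\tau}$, then $q=igq_0$ and $p=(1-\frac i2b)g$. Since $|g|=1$, $|q_0|\leq\frac12$ and $|1-\frac i2b|\geq1$, we obtain
\begin{align*}
|\Delta q|\leq\delta+\tfrac12|\Delta g|,\qquad|\Delta g|\leq|\Delta p|+\tfrac12\delta.
\end{align*}
Thus $|\Delta q|\leq\frac12|\Delta p|+\frac54\delta$, which implies \eqref{eq:q}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:data} completed]
Let $u=(u_1,u_2)\colon B_1\to\C^2=\R^4$, extended by $u(0)=0$, and
\begin{align*}
X=Du=\begin{pmatrix}X_1\\X_2\end{pmatrix},\qquad Y=\begin{pmatrix}16\,Y_1\\Y_2\end{pmatrix},\qquad f=16f_1+f_2.
\end{align*}
Lemmas~\ref{l:first} and~\ref{l:second} give
\begin{align*}
\cD=16\,\cD_1+\cD_2\geq2\delta^2+\tfrac12|\Delta p|^2,
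\end{align*}
and then $|\Delta Y|^2\leq C\cD$ and $|\Delta X|\leq C\rho(\sqrt\cD)+C\sqrt\cD$. Since $\rho(t)\geq t$, this proves \eqref{eq:data}.

As $0\leq\tau(s)\leq s$, the maps $u_1,v_1,u_2$ tend to $0$ at the origin and their gradients are $O(1+\log(1/|x|))$. So they belong to $H^1(B_1)$. The cofactor matrix of the gradient of an $H^1$ map is divergence-free, hence $\dv Y=0$ in all of $B_1$.

Finally we use \eqref{eq:tau}. If $g=e^{i\tau}$, then $Du$ is bounded, while $u_2(x)/x=e^{i\tau(s)}$ has no limit as $x\to0$ along the positive real axis. So $u$ is Lipschitz and not differentiable at $0$. If $g=\tau$, then $|u_2(x)|/|x|\to\infty$ as $x\to0$, so $u$ is not Lipschitz near $0$.
\end{proof}

\section{Proof of Theorem~\ref{t:main}}\label{s:proof}

\noindent\textbf{Step 1.} We prove (i). Let $Y=DF(X)$, $Y'=DF(X')$ and $Z=X-(Y-Y')/L$. Convexity and the Lipschitz bound on $DF$ give
\begin{align*}
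F(X')+Y':(Z-X')\leq F(Z)\leq F(X)+Y:(Z-X)+\frac L2|Z-X|^2.
\end{align*}
Comparing the two outer terms, we find
\begin{align*}
F(X)-F(X')-Y':(X-X')\geq\frac1{2L}|Y-Y'|^2.
\end{align*}
Adding the same inequality with $X$ and $X'$ exchanged yields the classical estimate
\begin{align}\label{eq:coco}
|Y-Y'|^2\leq L\,(X-X'):(Y-Y').
\end{align}
Thus the graph $K$ of $DF$ satisfies \eqref{eq:K}. If $u$ is a minimizer, then $DF(Du)$ is a divergence-free $L^2$ field, and Lemma~\ref{l:cont} shows that $u\in C^1(B_1;\R^m)$.

\medskip

\noindent\textbf{Step 2.} Assume now that \eqref{eq:dini} fails. We construct a modulus $\rho$ satisfying \eqref{eq:rho} and \eqref{eq:rhoomega}. Define a continuous increasing function $\rho_0$ on $[0,\infty)$ by
\begin{align*}
\rho_0(t)=\omega(r),\qquad\text{where }r\geq0\text{ is determined by }t^2=r\,\omega(r).
\end{align*}
For $t>0$ we have $\rho_0(t)=\omega(t^2/\rho_0(t))$, and the ratio $\rho_0(t)/t=\sqrt{\omega(r)/r}$ is nonincreasing and at least $1$. It follows that $\rho_0(t')\leq\rho_0(t)(1+t'/t)$ for all $t>0$ and $t'\geq0$. The right-hand side is affine in $t'$. So the least concave majorant $\rho_1$ of $\rho_0$ satisfies $\rho_0\leq\rho_1\leq2\rho_0$, and is a modulus.

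For any modulus $\mu$, the function
\begin{align*}
T\mu(t)=2\int_0^1\mu(\lambda t)\,d\lambda=\frac2t\int_0^t\mu(r)\,dr
\end{align*}
is a modulus with $\mu\leq T\mu\leq2\mu$, and it has one more continuous derivative than $\mu$ on $(0,\infty)$. We take $\rho=T(T\rho_1)$. Then $\rho$ is $C^2$ on $(0,\infty)$, and
\begin{align*}
\rho_0\leq\rho\leq8\rho_0,\qquad t\rho''+2\rho'=(t\rho)''=2(T\rho_1)'\geq0.
\end{align*}
As $\rho''\leq0$, this gives the first condition in \eqref{eq:rho}. For small $t$ we have $\rho_0(t)\leq1$, hence $\rho(t)\geq\omega(t^2)$, and the second condition follows from the failure of \eqref{eq:dini}. Lastly, by \eqref{eq:modulus},
\begin{align*}
\rho(t)\leq8\,\omega\big(t^2/\rho_0(t)\big)\leq8\,\omega\big(8t^2/\rho(t)\big)\leq64\,\omega\big(t^2/\rho(t)\big),
\end{align*}
which is \eqref{eq:rhoomega}.

\medskip

\noindent\textbf{Step 3.} We prove (ii). Let $u,Y,f$ be given by Proposition~\ref{p:data}, with either choice of $u$. Lemma~\ref{l:ext}, applied with $S=B_1\setminus\{0\}$, provides a convex $F$ on $\R^{4\times2}$ which satisfies \eqref{eq:class} and $DF(Du)=Y$ in $B_1\setminus\{0\}$. Since $\dv Y=0$, for every $\varphi\in H^1_0(B_1;\R^4)$ we have
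\begin{align*}
\int_{B_1}F(Du+D\varphi)\,dx\geq\int_{B_1}F(Du)\,dx+\int_{B_1}Y:D\varphi\,dx=\int_{B_1}F(Du)\,dx.
\end{align*}
This settles the case $m=4$. For $m>4$ we append zero components to $u$, and add to $F$ half the squared norm of the new rows. This preserves \eqref{eq:class}, with a larger $L$, because $\omega(t)\geq t$.
\qed

\begin{proof}[Proof of Corollary~\ref{c:analytic}]
Let $M\geq\|Du\|_\infty$ and $K=\{(X,DF(X))\colon|X|\leq M\}$. Let $L$ be a Lipschitz constant of $DF$ on the ball of radius $3M$. If $|X|,|X'|\leq M$, then the point $Z$ in Step~1 lies in that ball, so \eqref{eq:coco} holds on $K$.

We next use \L ojasiewicz's inequality \cite[\S6]{BM}: if $h$ is real-analytic on $\R^N$ and has a zero, then on each compact set $|h|\geq c\dist(\cdot,\{h=0\})^k$ for some $c>0$ and $k\geq1$. By strict convexity, the analytic function $h(X,X')=|DF(X)-DF(X')|^2$ vanishes exactly on the diagonal. So there are $C>0$ and $\nu\in(0,1]$ such that
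\begin{align*}
|X-X'|\leq C\,|DF(X)-DF(X')|^\nu\qquad\text{for }|X|,|X'|\leq M.
\end{align*}
Lemma~\ref{l:cont} therefore applies with $\omega(t)=t+t^\nu$.
\end{proof}

\begin{remark}\label{r:holder}
If $\omega$ satisfies \eqref{eq:dini}, the constructions of Section~\ref{s:data} and Steps~2--3 still produce an integrand satisfying \eqref{eq:class} and a minimizer $u$; the only change is that $\tau$ stays bounded. Take $\omega(t)=t+t^\nu$ with $0<\nu<1$. Then $\rho(t)$ is comparable to $t^\kappa$ near $0$, where $\kappa=2\nu/(1+\nu)<1$, and by \eqref{eq:ode} the function $b(s)$ is comparable to $(1+s)^{-1/(1-\kappa)}$. Hence $|u_1(x)|/|x|=a(s)$ tends to $0$ like a negative power of $\log(1/|x|)$. So $Du$ is not H\"older continuous at the origin, for any exponent.
\end{remark}

\section{A $2\times2$ counter-example}\label{s:2x2}

When ellipticity is lost from both sides, singularities appear with only two components, and even H\"older moduli do not prevent them.

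\begin{proposition}\label{p:2x2}
There is a strictly convex $F\in C^1(\R^{2\times2})$ such that $DF$ is a homeomorphism of $\R^{2\times2}$, both $DF$ and $(DF)^{-1}$ have modulus of continuity $C(t+t^{1/3})$, and the Lipschitz map $u(z)=z^2/|z|$, which is not $C^1$, is a minimizer of \eqref{eq:energy}.
\end{proposition}

By \eqref{eq:grad}, the gradient of $u$ and its cofactor matrix are
\begin{align*}
X_\theta=\tfrac12\big[3e^{i\theta},-e^{3i\theta}\big],\qquad Y_\theta=\cof X_\theta=\tfrac12\big[3e^{i\theta},e^{3i\theta}\big].
\end{align*}
Up to normalization, $\theta\mapsto X_\theta$ is the curve associated with the Aviles--Giga functional in \cite{LP,LLP20}, where the quartic bound below appears. Lacombe and Lamy \cite{LL} used this curve to build a singular solution of a scalar monotone equation which is not variational. Here we embed the pairs $(X_\theta,Y_\theta)$ in the graph of a gradient.

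\begin{lemma}\label{l:quartic}
With $c_0=1/162$, we have $Y_\vartheta:(X_\vartheta-X_\theta)\geq c_0|X_\theta-X_\vartheta|^4$ for all $\theta,\vartheta\in\R$.
\end{lemma}

\begin{proof}
With $\phi=\theta-\vartheta$ and $\ell^2=2(1-\cos\phi)$, the left-hand side equals
\begin{align*}
\tfrac12\big(9(1-\cos\phi)-(1-\cos3\phi)\big)=2(1-\cos\phi)^2(2+\cos\phi)\geq\tfrac12\ell^4.
\end{align*}
On the other hand, $|X_\theta-X_\vartheta|^2=\frac12(9\ell^2+|e^{3i\theta}-e^{3i\vartheta}|^2)\leq9\ell^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:2x2}]
We build one convex extension for each of the two H\"older bounds. We then average their resolvents, an operation known as the proximal average \cite{BGLW}.

\medskip
\noindent\textit{Step 1: two extensions.}
Let
\begin{align*}
G_1(X)=\max_\vartheta\big\{Y_\vartheta:(X-X_\vartheta)+c_0|X-X_\vartheta|^4\big\},\qquad G_2=(G_1\circ\cof)^*.
\end{align*}
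By Lemma~\ref{l:quartic} we have $G_1(X_\theta)=0$ and $Y_\theta\in\partial G_1(X_\theta)$. The function $\Phi=c_0|\cdot|^4$ satisfies \eqref{eq:parallel}, so the proof of \eqref{eq:mono} gives
\begin{align}\label{eq:G1}
(X-X'):(Y-Y')\geq\tfrac{c_0}{4}|X-X'|^4\qquad\text{if }Y\in\partial G_1(X),\ Y'\in\partial G_1(X').
\end{align}
The map $\cof$ is a linear isometric involution of $\R^{2\times2}$. Hence $Y\in\partial G_2(X)$ if and only if $\cof X\in\partial G_1(\cof Y)$. It follows that $Y_\theta\in\partial G_2(X_\theta)$, and that
\begin{align}\label{eq:G2}
(X-X'):(Y-Y')\geq\tfrac{c_0}{4}|Y-Y'|^4\qquad\text{if }Y\in\partial G_2(X),\ Y'\in\partial G_2(X').
\end{align}

\medskip
\noindent\textit{Step 2: averaging.}
Let $R_j=(I+\partial G_j)^{-1}$ and $R=(R_1+R_2)/2$. By Remark~\ref{r:moreau}, $R=D\psi$ for a convex $\psi\in C^1(\R^{2\times2})$, and by Step~1 we have $R(X_\theta+Y_\theta)=X_\theta$. Given $Z\neq Z'$, set
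\begin{align*}
W=Z-Z',\qquad P_j=R_j(Z)-R_j(Z'),\qquad P=R(Z)-R(Z').
\end{align*}
Since $Z-R_j(Z)\in\partial G_j(R_j(Z))$, the inequalities \eqref{eq:G1} and \eqref{eq:G2} yield
\begin{align*}
P:(W-P)&=\tfrac12P_1:(W-P_1)+\tfrac12P_2:(W-P_2)+\tfrac14|P_1-P_2|^2\\
&\geq\tfrac{c_0}{8}\big(|P_1|^4+|W-P_2|^4\big)+\tfrac14|P_1-P_2|^2.
\end{align*}
One of the matrices $P_1$, $W-P_2$, $P_2-P_1$ has norm at least $|W|/3$, because their sum is $W$. So, for an absolute constant $c>0$,
\begin{align}\label{eq:PW}
P:(W-P)\geq c\min(|W|^2,|W|^4).
\end{align}
In particular $|P|^2+|W-P|^2\leq|W|^2$. Combining this with \eqref{eq:PW}, we see that
\begin{align}\label{eq:both}
|P|\text{ and }|W-P|\text{ both lie between }c\min(|W|,|W|^3)\text{ and }|W|.
\end{align}

\medskip
\noindent\textit{Step 3: conclusion.}
By \eqref{eq:both}, the continuous maps $R$ and $I-R$ are injective and proper, hence homeomorphisms of $\R^{2\times2}$. So $\psi^*$ is $C^1$ with gradient $R^{-1}$, and $F=\psi^*-\frac12|\cdot|^2$ satisfies
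\begin{align*}
DF(R(Z))=Z-R(Z)\qquad\forall Z\in\R^{2\times2}.
\end{align*}
Thus $DF$ is a homeomorphism, under which an increment $P$ of the variable corresponds to an increment $W-P$ of the value. By \eqref{eq:PW} it is strictly monotone, so $F$ is strictly convex, and \eqref{eq:both} gives the two moduli of continuity. Finally $DF(X_\theta)=Y_\theta$, so $DF(Du)=\cof Du$ is divergence-free and $u$ is a minimizer.
\end{proof}

\end{document}
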